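\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{THM}{Theorem}
\newtheorem{COR}[THM]{Corollary}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Frac}{Frac}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\O{\mathcal O}
\def\A{\mathcal A}
\def\D{\mathcal D}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\H{\mathcal H}
\def\T{\mathcal T}
\def\V{\mathcal V}
\def\kk{\mathfrak k}
\def\hh{\mathfrak h}
\def\mm{\mathfrak m}
\def\KF{K_{\F}}
\def\KG{K_{\G}}
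\def\KH{K_{\H}}

\begin{document}

\title[Foliations of numerical dimension zero]{Foliations of numerical dimension zero and nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, in every dimension and codimension and up to finite covers, the foliations of numerical dimension zero without rational first integrals on complex projective varieties. They are built from varieties with trivial canonical class and from principal bundles over abelian varieties with two-step nilpotent structure group. Commutative algebraic groups suffice in codimension one, but not in codimension two.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The canonical class $\KF$ of a singular holomorphic foliation $\F$ on a complex projective variety is the first Chern class of its cotangent sheaf. Foliations for which this class is numerically trivial, or has numerical dimension zero, hold the place that abelian and Calabi--Yau varieties hold among varieties. Our purpose is to find their building blocks, with no restriction on the dimension or the codimension.

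\subsection{Previous results}
Foliations of numerical dimension zero on surfaces were classified by McQuillan \cite{McQ}, and regular codimension one foliations with $\KF\equiv0$ by Touzet \cite{Tou}. Loray, Pereira and Touzet \cite[Theorem 2]{LPT} treated codimension one foliations with canonical singularities and $\KF\equiv 0$ on projective manifolds. They showed that a finite \'etale cover splits as $Y\times Z$ with $K_Y$ trivial, the foliation coming from $Z$. Either $Z$ is a curve, or $Z$ is an equivariant compactification of a commutative algebraic group foliated by the cosets of a Lie subgroup. Druel \cite{Dr21} and Druel--Ou \cite{DO} extended this theorem to klt varieties. Through the foliated minimal model program, the latter authors also classified codimension one foliations with canonical singularities and numerical dimension zero on threefolds \cite[Corollary 1.3]{DO}.

In higher codimension the product structure is known for foliations with algebraic leaves, see \cite{LPT} and \cite[Theorem 1.5]{Dr21}. There are also structure theorems for regular foliations with vanishing Chern classes, of codimension two, or of rank two \cite{PT,Dr17,DPPT}, and an algebraicity theorem under a stability assumption \cite{HP}.

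\subsection{Main results}
We begin with the foliations that replace cosets in commutative groups. Let $A$ be an abelian variety, $H$ a connected linear algebraic group which is nilpotent of class at most two, and $P\to A$ a principal $H$-bundle. The $H$-invariant vector fields on $P$ form the Atiyah algebra $\At(P)$, an extension of $TA$ by $\ad(P)$. Choose a subspace $\kk$ of the center of $\Lie H$, a subspace $W\subset\Lie A$, and an involutive subbundle $\T\subset\At(P)$ on which this extension induces
\begin{equation}\label{E:model}
0\to \kk\otimes\O_A\to\T\to W\otimes\O_A\to0 .
\end{equation}
In other words, choose a flat connection along $W$ on $P$ modulo $\kk$. If $H$ acts faithfully and with an open orbit on a normal projective variety $Z_0$, then $\T$ generates a foliation $\G$ on $Z=P\times^HZ_0$. We call $(Z,\G)$ a \emph{nilpotent model}.

\begin{THM}\label{T:1}
Let $\F$ be a foliation with canonical singularities and $\KF\equiv0$ on a projective klt variety $X$. There is a quasi-\'etale cover $Y\times Z\to X$, where $Y$ has canonical singularities and $K_Y\sim0$, on which $\F$ becomes the pull-back of a foliation $\G$ on $Z$ with the following property: the normalized Zariski closure of a very general leaf of $\G$ has a finite \'etale cover which is a nilpotent model. If $\F$ has no rational first integral, one can take $(Z,\G)$ itself to be a nilpotent model.

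Conversely, a nilpotent model whose foliation is not uniruled has trivial canonical class $\KG$, and $\G$ has canonical singularities.
\end{THM}

Here first integrals are non-constant, and a foliation is uniruled if a rational curve tangent to it passes through a general point.

The classification holds birationally for a larger class. We say that $\F$ has \emph{numerical dimension zero} if it is not uniruled and $\KF$ has numerical dimension zero on some smooth projective model. This is the case if $\F$ has canonical singularities and $\nu(\KF)=0$ on a normal projective variety. We say that $(X',\F')$ \emph{dominates} $(X,\F)$ if $\F'$ is the pull-back of $\F$ under a generically finite dominant rational map $X'\dashrightarrow X$.

\begin{THM}\label{T:2}
A non-uniruled foliation $\F$ on a projective variety has numerical dimension zero if, and only if, it is dominated by the pull-back to $Y\times Z$ of a foliation $\G$ on $Z$, where $Y$ has canonical singularities and $K_Y\sim0$, $Z$ is a projective manifold, and $T\G$ is a numerically flat vector bundle. The leaf closures of $\G$ can be required to be as in Theorem \ref{T:1}.

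If $\F$ has no rational first integral, it has numerical dimension zero if, and only if, it is dominated in this way with $(Z,\G)$ a nilpotent model.
\end{THM}

No minimal model program or reduction of singularities for foliations is used. In codimension one we get McQuillan's classification in all dimensions.

\begin{COR}\label{C:3}
A codimension one foliation of numerical dimension zero is dominated by the pull-back to $Y\times Z$, with $Y$ as above, of a foliation $\G$ on $Z$ of one of two kinds. Either $Z$ is a curve foliated by points, or $Z$ is an equivariant compactification of a commutative algebraic group and $\G$ is induced by a codimension one Lie subgroup.
\end{COR}

The literal extension of \cite[Theorem 2]{LPT} to higher codimension is false, even birationally, and $H$ cannot always be taken commutative.

\begin{THM}\label{T:4}
There are rank two foliations on projective manifolds, with canonical singularities, trivial canonical bundle and no rational first integral, of the following two kinds.
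\begin{enumerate}
\item The manifold is a fourfold, and the foliation is not dominated by the pull-back to any product $Y\times C$ of a translation invariant foliation on a commutative algebraic group $C$.
\item The manifold is a fivefold and a nilpotent model, but none of its finite \'etale covers is a nilpotent model with $H$ commutative.
\end{enumerate}
\end{THM}

When there are first integrals we describe the very general leaf closure, but we do not list the families in which these closures can vary.

\subsection{Outline}
After the preliminaries of Section \ref{S:prelim}, we split off the factor $Y$ in Section \ref{S:alg}. What remains has no algebraic subvarieties in its very general leaf. In Section \ref{S:sym} this property produces many symmetric differentials along the leaves. Filtering sections by their order along leaves is the method of the algebraicity criteria of \cite{Bost,BM,CP}. In Section \ref{S:flat} we deduce that the tangent sheaf is flat away from the negative part of $\KF$. Flatness criteria for sheaves with vanishing first Chern class can be found in \cite{HP,CDM}; our additional difficulty is the negative part. It is removed in Section \ref{S:reg}, by means of the exponential map of the leaves and of the Shafarevich map. The use of the latter for foliations with flat tangent bundle comes from \cite{PT,DPPT}. Section \ref{S:structure} identifies the leaf closures, concludes the proofs, and gives the examples.

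\section{Preliminaries}\label{S:prelim}

\subsection{Foliations}
A foliation $\F$ on a normal variety is a saturated involutive subsheaf $T\F$ of the tangent sheaf. It is \emph{purely transcendental} if no algebraic subvariety of positive dimension tangent to $\F$ passes through a very general point. Any foliation is the pull-back of a purely transcendental one under a dominant rational map with irreducible general fibers, see \cite[Section 2.3]{LPT}. These fibers define the \emph{algebraic part} of $\F$. A foliation has no rational first integral exactly when its very general leaf is Zariski dense \cite{Bon}.

Let $\F$ be a non-uniruled foliation on a projective manifold. By \cite{CP}, every subsheaf of $T\F$ has non-positive degree on every movable curve class. In particular $\KF$ is pseudo-effective, and so is the canonical class of any subfoliation. Conversely, if $\KF$ is pseudo-effective on all smooth models, the proof of \cite[Theorem 3.7]{LPT} shows that $\F$ is not uniruled. This applies under the hypotheses of Theorem \ref{T:1}.

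A divisor is \emph{contracted} by a surjective morphism if its image has codimension at least two. For a generically finite morphism $f$ of projective manifolds, a local computation gives
\begin{equation}\label{E:ram}
K_{f^*\F}\sim f^*\KF+\sum(e_D-1)D+(\text{a contracted divisor}),
\end{equation}
where $D$ runs through the non-contracted ramification divisors which are not invariant, and $e_D$ is the ramification index.

By flattening, a dominant rational map $X_0\dashrightarrow B_0$ of projective varieties is birational to a morphism $X\to B$ of projective manifolds such that $X\to X_0$ is a morphism contracting every divisor contracted by $X\to B$. We call this a \emph{prepared model}.

\subsection{Rigid divisors}
We write $\nu$ for Nakayama's numerical dimension $\kappa_\sigma$. A reduced divisor $N=\sum N_i$ on a projective manifold $X$ is \emph{rigid} if $\nu(N)=0$. The following facts are in \cite[Chapters III and V]{Nak}.

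The $N_i$ are numerically independent, and an effective divisor numerically equivalent to a divisor supported on $N$ is equal to it. If $D$ and $tN-D$ are pseudo-effective for some $t$, then $D$ is numerically equivalent to an effective divisor supported on $N$. No non-zero effective divisor supported on $N$ lies in the closed movable cone. Finally, the condition $\nu(D)=0$ is unaffected by pulling back under a surjective morphism and, if the morphism is generically finite, by then adding an effective contracted divisor.

Fix a rigid divisor $N$ and a very ample divisor $L$, and put $U=X\setminus N$ and $n=\dim X$. Let $\sigma_i$ denote the asymptotic multiplicity along $N_i$ of a pseudo-effective class.

\begin{lemma}\label{L:rigid}
There is a positive integer $c$ such that, for $t\ge0$,
\[
\sigma_i\Big(tL+\sum z_jN_j\Big)\ge z_i-ct
\]
whenever this class is pseudo-effective. Consequently, sections of $L^m$ over $U$ have poles of order at most $cm$. Moreover, if $|M|$ has no fixed component and $tL+\sum z_jN_j-M$ is pseudo-effective, then so is $t(L+cN)-M$.
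\end{lemma}
\begin{proof}
Subtract $\sum\sigma_iN_i$ from the class, and write the result as $tL+Z_+-Z_-$, with $Z_\pm$ effective, supported on $N$, and without common component. All asymptotic multiplicities of $tL+Z_+$ vanish, so this class is in the closed movable cone. If the coefficients of $Z_+$ were not bounded by a constant times $t$, rescaling and passing to the limit would put a non-zero effective divisor supported on $N$ in that cone.

For the last assertion, subadditivity shows that the given difference has $\sigma_i\ge z_i-ct$. It therefore stays pseudo-effective after subtracting $\sum(z_i-ct)N_i$.
\end{proof}

\subsection{Numerically flat bundles}
A vector bundle is numerically flat if it is nef and has nef dual. On a projective manifold this means that it is a successive extension of unitary flat bundles \cite{DPS}. We use two results of Simpson \cite[Theorem 2 and Section 3]{Sim}. A semistable reflexive sheaf with $c_1\cdot L^{n-1}=\mathrm{ch}_2\cdot L^{n-2}=0$ is a numerically flat bundle. A numerically flat bundle carries a canonical flat connection, compatible with morphisms and pull-backs.

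\begin{lemma}\label{L:poles}
Let $\V$ be a vector bundle on $X$.
\begin{enumerate}
\item If $\V^*$ is nef, every algebraic section of $\V$ over $U$ is regular on $X$.
\item There is $m_0$, independent of $\V$, with the following property. If $\V$ is numerically flat, then $\V\otimes L^{m_0}$ is globally generated and $\V$ is a subbundle of a sum of copies of $L^{m_0}$. Hence, for $m\ge m_0$, the non-zero sections of $\V\otimes L^m$ over $U$ have pole orders and multiplicities bounded in terms of $m$ alone, and
\[
\rk\V\le h^0(U,\V\otimes L^m)\le Cm^n\rk\V
\]
with $C$ independent of $\V$ and $m$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $Z$ be the divisor of zeros and poles of the section, and $Z_N$ its part supported on $N$. The map $\V^*\to\O_X(-Z)$ is onto in codimension one, so $-Z$ is the image of a nef divisor on a blow-up. Thus $-Z_N=-Z+(Z-Z_N)$ is pseudo-effective with all $\sigma_i$ equal to zero. Lemma \ref{L:rigid} with $t=0$ gives $Z_N\ge0$.

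(2) Kodaira vanishing for the unitary graded pieces and Castelnuovo--Mumford regularity show that $\V\otimes K_X\otimes L^{n+1}$ is globally generated. The same holds for $\V^*$. The other assertions follow from Lemma \ref{L:rigid}, since $\V$ also injects as a sheaf in $\rk\V$ copies of $L^{m_0}$.
\end{proof}

\section{Splitting off the algebraic part}\label{S:alg}

Let $\F$ have numerical dimension zero, and let $\H$ be its algebraic part. Start from a model on which $\nu(\KF)=0$, and take a prepared model $\pi:X\to B$ of the map defining $\H$. Write $\F=\pi^*\G$. The generically surjective map $T\F\to\pi^*T\G$ gives
\[
\KF\sim\KH+\pi^*\KG+R+(\text{a divisor contracted by }\pi).
\]
Here $R$ is effective, and it contains every divisor which dominates a non-invariant divisor of $B$ with multiplicity at least two. Let $N$ be a rigid divisor which contains the divisors contracted by $\pi$ and supports a divisor numerically equivalent to $\KF$. As $\KH$ and $\KG$ are pseudo-effective,
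\begin{equation}\label{E:support}
\text{$R$ is supported on $N$, and so are $\KH$ and $\pi^*\KG$ up to $\equiv$.}
\end{equation}

\begin{prop}\label{P:splitklt}
Under the hypotheses of Theorem \ref{T:1}, there is a quasi-\'etale cover $Y\times Z$, with $Y$ canonical, $K_Y\sim0$ and $Z$ klt, on which $\F$ is the pull-back of a purely transcendental foliation on $Z$ with numerically trivial canonical class.
\end{prop}
\begin{proof}
Druel's theorem \cite[Theorem 1.5]{Dr21} says that an algebraically integrable foliation with canonical singularities and numerically trivial canonical class on a projective klt variety is given, on a quasi-\'etale cover, by the projection of a product of klt varieties onto a factor.

Start the construction above from a small $\Q$-factorialization, with $N$ the divisor contracted onto it. By (\ref{E:support}), $\KH\equiv0$ on the $\Q$-factorialization. The discrepancy divisors of $\H$ are pseudo-effective and contracted, hence effective, so Druel's theorem applies there. The canonical class of the resulting fiber is torsion \cite[V.4.9]{Nak}. Hence $\KH$ is torsion, and in particular $\Q$-Cartier, on the original variety. We apply the theorem again on that variety and replace the fiber by its index one cover.
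\end{proof}

\begin{prop}\label{P:split}
A foliation of numerical dimension zero is dominated by the pull-back to $Y\times Z$, with $Y$ canonical and $K_Y\sim0$, of a purely transcendental foliation of numerical dimension zero on $Z$.
\end{prop}
\begin{proof}
\emph{Step 1: isotriviality.} Let $X'\to B'$ be a weak semistable reduction of $\pi$ \cite{AK}, with $X'$ mapping to $X$. It is flat with reduced fibers, so $K_{X'/B'}$ is the canonical class of the pull-back of $\H$. The map $X'\to X$ is branched only over vertical divisors, which are $\H$-invariant. By (\ref{E:ram}) and (\ref{E:support}), a resolution $X''$ of $X'$ has $\nu(K_{X''/B'})\le0$.

The very general fiber of $\pi$ is not uniruled, and its numerical dimension is at most $\nu(K_{X''/B'})$ by \cite[V.4.1]{Nak}. So it has a minimal model with torsion canonical class \cite{Dr11}. The same holds for the generic fiber over $K=\C(B)$ \cite[Theorem 2.12]{HX}; call this model $X_K$. For fibers with good minimal models, the variation is at most $\kappa(K_{X''/B'})$ \cite[Theorem 1.1]{Kaw}. Therefore $X_{\bar K}$ is birational, hence isomorphic in codimension one, to $(Y_0)_{\bar K}$, where $Y_0$ is a terminal $\Q$-factorial complex variety with torsion canonical class.

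A sufficiently divisible polarization of $X_K$ transforms into a big line bundle algebraically equivalent to a line bundle $L_0$ defined over $\C$. The group $\Aut^0(Y_0)$ is an abelian variety of the same dimension as $\Pic^0(Y_0)$ \cite[Section 8]{Kaw}. As $L_0$ is big, $g\mapsto g^*L_0\otimes L_0^{-1}$ is an isogeny between them. So we may assume that the transform is $L_0$. Then $X_K$ is a form of the polarized complex variety $Y=\mathrm{Proj}\bigoplus H^0(Y_0,L_0^m)$. The polarized automorphism group of $Y$ is linear, hence finite because $Y$ is not uniruled. It follows that $X$ is birational to $(Y\times B_1)/\Gamma$, where $B_1\to B$ is a finite normal Galois cover whose group $\Gamma$ acts faithfully on $Y$.

\emph{Step 2: ramification.} We claim that $\pi^*D$ is supported on $N$ for every non-invariant branch divisor $D$ of $B_1\to B$.

A $\Gamma$-invariant generator $\omega$ of some $mK_Y$ is a rational section of $m\KH$ on $X$. It has no horizontal poles, as $Y$ is canonical. Let $X_1$ be the normalization of $X$ in $\C(Y\times B_1)$; by (\ref{E:ram}) the canonical class of $\H$ pulls back to that of the induced foliation. Along a divisor of $X_1$ dominating a divisor $D_1\subset B_1$, the order of $\omega$ is $m$ times the log discrepancy for the pair $(Y\times B_1,Y\times D_1)$. This pair is plt over the generic point of $D_1$. So the order is non-negative, and it is zero only for $Y\times D_1$ itself. Thus the poles of $\omega$ on $X$ lie in $N$, and (\ref{E:support}) implies that its zeros do too.

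Suppose that a component $D_X$ of $\pi^*D$ is not in $N$. By (\ref{E:support}) it dominates $D$ with multiplicity one. Let $D_1$ lie over $D$. Over the generic point of $D_X$ we have $X_1=X\times_BB_1$. Hence the inertia group of $D_1$ fixes pointwise a divisor of $X_1$ lying over $D_X$ and $D_1$. Since $\omega$ does not vanish along this divisor, it is $Y\times D_1$. The inertia group therefore acts trivially on $Y$, and so is trivial. This contradiction proves the claim.

By the claim and (\ref{E:support}), $\nu(\KG+\sum D)=0$, where $D$ runs through the non-invariant branch divisors. By (\ref{E:ram}), the pull-back of $\G$ to a resolution $Z$ of $B_1$ has numerical dimension zero. It remains to replace $Y$ by its index one cover.
\end{proof}

\section{Symmetric differentials along transcendental leaves}\label{S:sym}

In this section and the next, $\F$ is a purely transcendental foliation of rank $r\ge1$ on a projective manifold $X$ of dimension $n\ge2$. We assume that
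\[
\KF\equiv\sum a_iN_i,\qquad a_i\in\Q,
\]
where $N=\sum N_i$ is rigid and has simple normal crossings. We keep $L$, $U$ and $c$ from Section \ref{S:prelim}, and put $E=T^*\F$. Symmetric powers are taken reflexive.

\begin{prop}\label{P:sym}
For every $\varepsilon>0$ there are positive integers $m\le\varepsilon k$ and sections $s_1,\dots,s_p$ of $\Sym^kE\otimes L^m$ such that, for general $x\in X$, the forms $s_j(x)$ have no common zero of multiplicity at least $k/(r+1)$ on $\P(E_x)$.
\end{prop}

\subsection{Jets along a leaf}

\begin{lemma}\label{L:jets}
Let $x\in X$ be very general and let $C>0$. For $l\gg0$, the sections of $L^l$ generate the jets of order $\lceil Cl\rceil$ at $x$ along the leaf through $x$.
\end{lemma}
\begin{proof}
Let $(R,\mm)$ be the analytic local ring of the leaf at $x$, and use affine coordinates for the embedding given by $L$. For an ideal $I\subset R$, let $\delta_I(k)$ be the least $d$ such that the polynomials of degree at most $d$ surject onto $R/(I+\mm^k)$. We show by Noetherian induction that $\delta_I(k)=o(k)$. The lemma is the case $I=0$.

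The assertion is clear if $R/I$ has finite length. Let $e=\dim R/I>0$ and let $b$ be a positive integer. There is a polynomial $f\notin I$, of degree at most $d$ for some $d\geq1$, which lies in $I+\mm^{bd}$. Otherwise the Hilbert function of the Zariski closure of the germ $V(I)$ would be $O(d^e)$. A component of $V(I)$ would then be a branch of an $e$-dimensional algebraic variety, which is excluded by the choice of $x$.

Modulo $I+\mm^k$, each element of $R$ has the form $p_0+fu$, with $p_0$ a polynomial of degree at most $\delta_{I+(f)}(k)$. Repeat this with $u$, and note that $f^j\in I+\mm^k$ for $j\ge k/bd$. We get
\[
\delta_I(k)\le\delta_{I+(f)}(k)+k/b .
\]
The first term is $o(k)$ by induction, and $b$ is arbitrary.
\end{proof}

\subsection{Counting sections}
Put $D=L+cN$ and $\V=\bigoplus_{j\le k}\Sym^jE$. The \emph{rank} of a space of sections is the rank of the subsheaf that it generates.

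\begin{lemma}\label{L:count}
Let $S\subset H^0(X,\V(mD))$, $m\ge1$, have rank $\rho$ and generate the subsheaf $\mathcal S$. Then $\rho mD-c_1(\mathcal S)$ is pseudo-effective, and $\dim S\le C_0\rho m^n$ with $C_0$ independent of $k$, $m$ and $S$.
\end{lemma}
\begin{proof}
For a movable class $\gamma$ we have $\mu_{\gamma,\min}(E)\ge0$, hence $\mu_{\gamma,\max}(E)\le\KF\cdot\gamma$. Maximal slopes are additive in tensor products \cite{GKP}, so $\mu_{\gamma,\max}(\V)\le k\KF\cdot\gamma$. By \cite{BDPP}, $\rho(mD+k\KF)-c_1(\mathcal S)$ is pseudo-effective. The line bundle $\det\mathcal S$ is generated in codimension one, so Lemma \ref{L:rigid} gives the first assertion.

In particular, non-zero sections of $\det\mathcal S$ have multiplicity at most $\rho me$ at any point, where $e=D\cdot L^{n-1}$. Choose a point at which $\mathcal S$ is a subbundle. Taking exterior products, we see that the elements of $S$ vanishing to order $2me$ there form a subspace of rank at most $\rho/2$. Its codimension is at most $\rho(2me)^n$. Induction on $\rho$ gives $\dim S\le2\rho(2me)^n$.
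\end{proof}

\subsection{Proof of Proposition \ref{P:sym}}
Fix a small $\eta=1/Q$, with $Q$ an integer. By Fujita approximation and the orthogonality estimate \cite[Theorem 4.1]{BDPP}, there are a birational morphism $\mu:\tilde X\to X$ and an ample $\Q$-divisor $M$ with $\mu^*D-M$ effective,
\[
M^n\ge\tfrac12\vol(D)\quad\text{and}\quad\mu^*D\cdot M^{n-1}\le(1+\eta)M^n .
\]
Choose $a$ such that $aM$ is an integral very ample divisor. Let $l$ be a large multiple of $a$, and put $k=\lceil Q^Ql/\varepsilon\rceil$ and $R=\rk\V$. The ranks of $H^0(\V(Q^ilD))$, $0\le i\le Q$, do not decrease. So there is $m=Q^il$ with $1\le i\le Q$ such that the ranks $\rho$ of $S=H^0(\V(mD))$ and $\rho_0$ of $H^0(\V(\eta mD))$ satisfy $\rho-\rho_0\le\eta R$. Note that $l\le\eta m$ and $m\le\varepsilon k$.

Off the singular set of $\F$, the bundle of leafwise $k$-jets of $L^l$ is filtered with graded bundle $\V\otimes L^l$. By Lemma \ref{L:jets} it contains $\O^{\oplus R}$. Twisting by $mD-lL$, we find for $l$ large
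\begin{equation}\label{E:lower}
\dim S\ge R\,h^0\big((m-l)D\big)\ge R(1-\eta)^{n+1}M^n\frac{m^n}{n!}.
\end{equation}

Let $\mathcal S$ be the sheaf generated by $S$. Take $n$ general members of $|aM|$. They meet in a set $\Sigma$ of $a^nM^n$ points, near which $\mu$ is an isomorphism and $\mathcal S$ is a subbundle. Suppose that a non-zero section of $\det\mathcal S$ vanishes to order $\beta$ on $\Sigma$. Intersect its divisor with a general complete intersection curve through $\Sigma$. Lemma \ref{L:count} gives
\[
\beta\le\rho(1+\eta)m/a .
\]

Let $S'\subset S$ consist of the sections vanishing to order at least $(1+\sqrt\eta)m/a$ on $\Sigma$, and let $\rho'$ be its rank. Multiplying $H^0(\V(\eta mD))$ by a power of one of the $n$ members, we see that the elements of $S$ vanishing to order $(1-\eta)m/a$ on $\Sigma$ have rank at least $\rho_0$. Choose $\rho$ generically independent sections, taking as many as possible from $S'$ and then from this second space. Their exterior product shows that
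\[
\rho'(1+\sqrt\eta)+(\rho_0-\rho')(1-\eta)\le\rho(1+\eta).
\]
Hence $\rho'\le3\sqrt\eta R$. Counting the conditions which define $S'$, and applying Lemma \ref{L:count} to $S'$, we get for $l$ large
\[
\dim S\le\rho(1+2\sqrt\eta)^nM^n\frac{m^n}{n!}+3C_0\sqrt\eta\,Rm^n .
\]
Together with (\ref{E:lower}) this gives $\rho\ge(1-C_1\sqrt\eta)R$, with $C_1$ independent of $\eta$.

The summands of $\V$ with $j\ge k/2$ carry at least half of its rank. For one of them, the sections of $\Sym^jE(mD)$ therefore span at a general point a subspace of codimension at most $2C_1\sqrt\eta\,\rk\Sym^jE$. For $j$ large, a zero of multiplicity $j/(r+1)$ imposes at least $\frac12(r+1)^{1-r}\rk\Sym^jE$ conditions. So there is no such common zero if $\eta$ is small. Finally $m\le2\varepsilon j$, and $\O_X(D)$ injects in a fixed power of $L$. \qed

\section{Flatness away from the rigid divisor}\label{S:flat}

\begin{prop}\label{P:flat}
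There is a generically finite morphism $X_1\to X$ from a projective manifold, finite and \'etale over $U$, such that the pull-back of $T\F_{|U}$ extends to a numerically flat bundle on $X_1$.
\end{prop}

We will modify $E$ along $N$, on a cover ramified to order $q$, so that it becomes nef up to an error $\delta/q$. The second Chern class is then at most a constant times $\delta^2/q^2$ and has denominator $2q^2$, so it cannot be positive when $\delta$ is small. Throughout this section, $C$ denotes constants independent of $\varepsilon$, $\delta$ and $q$.

\subsection{Weights along $N$}
Let $s=(s_1,\dots,s_p)$ be given by Proposition \ref{P:sym}. A rational basis $e_1,\dots,e_r$ of $E$ and real weights $\lambda_j$ define a valuation
\[
w\Big(\sum f_je_j\Big)=\min_j(\ord_{N_i}f_j+\lambda_j).
\]
It induces valuations on $\Sym^kE$ and $\det E$. We trivialize $L$ at the generic point of $N_i$.

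\begin{lemma}\label{L:weights}
For each $i$ there is such a valuation $w_i$ which takes the value $-a_i$ on a local generator of $\det E$ and satisfies $w_i(s_j)\ge-cm$ for all $j$.
\end{lemma}
\begin{proof}
If a one-parameter subgroup of $\mathrm{SL}_r$ drives a form of degree $k$ to zero, the form has multiplicity greater than $k/r$ at the coordinate point belonging to the variable of lowest weight. So $s$ is semistable at the generic point, by the Hilbert--Mumford criterion.

Let $K$ be the completion of $\C(X)$ along $N_i$, and use a local frame of $E$. By semistable reduction \cite[Lemma 5.3]{Mum}, there are a finite Galois extension $K'$ of $K$, $g\in\mathrm{SL}_r(K')$ and $u\in K'^*$ such that $u^{-1}g\cdot s$ is integral with semistable reduction. So some homogeneous invariant $I$, of degree $e>0$, satisfies $\ord I(s)=e\ord u$. Now $I(s)$ is a non-zero global section of $(\det E)^{ek/r}\otimes L^{em}$. Lemma \ref{L:rigid} gives $\ord u\ge ka_i/r-cm$. Giving the weight $-a_i/r$ to all vectors of the frame defined by $g$ solves the problem over $K'$.

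The valuations over $K'$ with the prescribed determinant form the Bruhat--Tits building of $\mathrm{SL}_r(K')$. Any two are diagonal in a common basis, so the conditions $w(s_j)\ge-cm$ define a closed convex subset. It is non-empty and Galois invariant, and hence contains a fixed point. As the residue characteristic is zero, a fixed point is diagonal in a basis defined over $K$ \cite{Pra}. Approximating this basis by a rational one does not change the valuation.
\end{proof}

Fix $0<\delta<1/r$. By Dirichlet's theorem there is a positive integer $q$, bounded in terms of $\delta$ independently of the weights, such that all $qa_i$ are integers and all the weights are within $\delta/q$ of $\frac1q\Z$. Because of this bound we can choose $\varepsilon$ at the outset so that $\varepsilon\le\delta/q$. Round the weights to $\frac1q\Z$. Since $r\delta<1$, the new valuations $w_i'$ induce the same valuations on $\det E$. Moreover $w_i'(s_j)\ge-Ck\delta/q$.

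Choose $l$ such that all $lL-N_i$ are very ample. Let $\Delta$ be the sum of $N$ and of $n+1$ general members of each of the systems $|lL|$ and $|lL-N_i|$. This divisor is chosen independently of $q$. Each of its components is defined, near each point, by a unit of $X\setminus\Delta$. Extracting the $q$-th roots of all these units thus gives an abelian cover $f:X'\to X$ with $X'$ smooth, $f^*\Delta=q\Delta'$, and
\[
\Omega^1_{X'}(\log\Delta')=f^*\Omega^1_X(\log\Delta).
\]
Let $E'$ be the reflexive sheaf on $X'$ which agrees with the reflexive pull-back of $E$ over $U$, and is given by $w_i'\ge0$ above $N_i$. It is Galois equivariant and $c_1(E')\equiv0$. The $s_j$ give invariant sections of $\Sym^kE'\otimes f^*L^{m'}$, for some $m'\le Ck\delta/q$.

\subsection{Approximate nefness}
Let $S\subset X$ be a general complete intersection surface for $L$, and let $S'=f^{-1}(S)$. Then $S'$ is smooth and $E'$ is locally free along it. Let $\xi$ be the tautological class on $\mathbf P=\P(E'_{|S'})$. We also write $L$ for the pull-backs of $L$.

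\begin{lemma}\label{L:nef}
If $\delta$ is small enough, then $\xi+C(\delta/q)L$ is nef.
\end{lemma}
\begin{proof}
Put $t=(r+1)m'/k\le C\delta/q$. The $s_j$ define a semipositive singular metric on $(r+1)\xi+tL$. On a general fiber of $\mathbf P\to S'$ its Lelong numbers are less than one, so its multiplier ideal there is trivial. The direct image of $K_{\mathbf P/S'}+(r+1)\xi$ is $E'\otimes\det E'$, and $\det E'$ is unitary flat. By the positivity of direct images \cite{BP,PTa}, which is local on the base, the twist of $E'_{|S'}$ by $tL$ has a singular Hermitian metric of semipositive curvature. That is, the dual metric $h$ is such that $\log|v|_h^2$ is plurisubharmonic.

We obtain positive currents $\Theta$ on $\mathbf P$, of class $\xi+tL$, and $\Theta_{\det}$ on $S'$, of class $rtL$. Since $h$ is locally bounded above, $|v|^2_h/|v|^2$ is locally bounded below by a positive multiple of $\det h$. So the Lelong number of $\Theta$ at a point is at most that of $\Theta_{\det}$ at its image. The current $\Theta_{\det}$ is Galois invariant, hence the pull-back of a current of class $rtL$ on $S$. The Lelong numbers of $\Theta$ are therefore at most $C\delta/q$ over $S'\setminus\Delta'$, and at most $C\delta$ over $\Delta'$.

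Fix a curve $B\subset S'$, and let $\Gamma\to\mathbf P$ be a smooth projective curve dominating $B$. We divide all degrees by the degree of $L$. Let $-\mu\le 0$ be the minimal slope of $E'$ on the normalization of $B$. It is the infimum of $\xi\cdot\Gamma$ over all such $\Gamma$, and the maximal slope is at most $(r-1)\mu$. Let $\mathcal N$ be the kernel of ${\Omega^1_{\mathbf P}}_{|\Gamma}\to\Omega^1_\Gamma$, and let $\lambda$ be the generic Lelong number of $\Theta$ along the image of $\Gamma$.

By Demailly's approximation \cite{Dem}, there is a fixed ample divisor $G$ such that, for all sufficiently divisible $b$, some section of $b(\xi+tL)+G$ has multiplicity $j\le b\lambda$ along that image. Its $j$-jet is a non-zero section of $\Sym^j\mathcal N\otimes\O(b(\xi+tL)+G)$ on $\Gamma$. Letting $b\to\infty$ gives
\begin{equation}\label{E:curve}
\xi\cdot\Gamma+t+\lambda\max(0,\mu_{\max}(\mathcal N))\ge0 .
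\end{equation}

The bundle $\mathcal N$ contains the line bundle $\mathcal N_0=\ker({\Omega^1_{S'}}_{|\Gamma}\to\Omega^1_\Gamma)$, and the quotient embeds in $\Omega^1_{\mathbf P/S'}\subset E'(-\xi)$. If $B\not\subset\Delta'$, then $\mathcal N_0$ embeds in $f^*\Omega_S^1(\log\Delta)$, so $\deg\mathcal N_0\le C$. If $B$ lies over a component $\Delta_i$ of $\Delta$, then $\mathcal N_0$ is the restriction of $-\frac1qf^*\Delta_i$, so $\deg\mathcal N_0\le C/q$. In both cases $\lambda\deg\mathcal N_0\le C\delta/q$. Letting $\xi\cdot\Gamma$ tend to $-\mu$ in (\ref{E:curve}), we find
\[
\mu\le C\delta/q+C\delta\mu .
\]
For small $\delta$ this gives $\mu\le 2C\delta/q$.
\end{proof}

\subsection{Proof of Proposition \ref{P:flat}}
Let $d=\deg f$. A Galois invariant subsheaf of $E'$ has $L$-degree in $\frac dq\Z$, because its determinant has an invariant rational section. By Lemma \ref{L:nef}, the maximal destabilizing subsheaf has degree at most $Cd\delta/q$. So $E'$ is semistable if $\delta$ is small.

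The top self-intersection of the nef class of Lemma \ref{L:nef} is non-negative. Since $c_1(E')\equiv0$, this reads
\[
c_2(E'_{|S'})\le Cd\,\delta^2/q^2 .
\]
We claim that $c_2(E'_{|S'})=-\mathrm{ch}_2(E'_{|S'})$ lies in $\frac d{2q^2}\Z$. Indeed, $E'_{|S'}$ contains the pull-back of its invariant direct image, which is a vector bundle on $S$. The quotient is an equivariant sheaf supported on $\Delta'$. Decomposing under the inertia groups, we can filter it by equivariant sheaves of finite length and by sheaves $\O_{\Delta_i'}(j\Delta_i'+Z)$, where $q\Delta_i'=f^*(\Delta_i\cap S)$ and $Z$ is an invariant divisor on $\Delta_i'$. The latter have $\mathrm{ch}_2=(j-\frac12)\Delta_i'^2+\deg Z$. Both $\Delta_i'^2$ and the cardinality of any Galois orbit lie in $\frac d{q^2}\Z$, and the claim follows.

For $\delta$ small we conclude that $c_2(E'_{|S'})\le0$. By the Bogomolov inequality and Simpson's theorem, $E'$ is numerically flat.

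The canonical connection of $E'$ is Galois invariant. Invariant holomorphic $1$-forms descend, so it descends to an algebraic flat connection on $E_{|U}$, first in codimension one and then by reflexivity. The local monodromy groups along $N$ are finite. By Selberg's lemma, the monodromy group becomes torsion free on a finite \'etale cover $U_1\to U$. Let $X_1\to X$ be a normal crossing compactification of $U_1$. The local monodromies are now trivial, so the local system extends to $X_1$. The associated flat bundle and $E'$ have the same pull-back to a manifold dominating $X_1$ and $X'$. Hence this bundle is numerically flat, and its identification with the pull-back of $E$ over $U_1$ is algebraic. \qed

\section{Removing the poles}\label{S:reg}

The goal of this section is the following result.

\begin{thm}\label{T:reg}
A purely transcendental foliation of numerical dimension zero is dominated by a foliation with numerically flat tangent bundle on a projective manifold.
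\end{thm}

We may assume that the rank $r$ is positive. By Proposition \ref{P:flat}, we may also assume that
\begin{equation}\label{E:setting}
\text{$T\F_{|U}=\T_{|U}$, with $\T$ numerically flat on $X$ and $N=X\setminus U$ rigid.}
\end{equation}
Local sections of $\T$ are then vector fields with poles along $N$. This situation persists on finite \'etale covers of $X$, and on blow-ups if the exceptional divisors are added to $N$.

\subsection{The exponential map}
Let $\Lambda$ be the formal completion of the total space of $\T$ along the zero section. In a local frame of $\T$, functions on $\Lambda$ are power series in $v=(v_1,\dots,v_r)$. Over $U$, the covariant derivative along $\F$ followed by symmetrization is a derivation $\zeta$ of degree one of $\bigoplus_j\Sym^j\T^*$. The formula
\[
\exp^*f=\sum_j\zeta^j(f)/j!=f+d_\F f+\cdots
\]
defines a morphism $\exp:\Lambda_{|U}\to U$. We show that it is meromorphic along $N$. The second half of the proof is modelled on Levi's extension theorem.

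\begin{prop}\label{P:exp}
Let $L$ be very ample and $f=u_0/u_1$ with $u_0,u_1\in H^0(X,L)$. Let $y$ be a scheme point of $X$, let $R=\widehat\O_{X,y}$, and let $h$ be a local equation of $N+\mathrm{div}(u_1)$. Then $F=\exp^*f\in R[1/h][[v]]$ belongs to $\Frac(R[[v]])$.
\end{prop}
\begin{proof}
\emph{Step 1: approximate denominators.} The bundle $\O_\Lambda/(v)^k=\bigoplus_{j<k}\Sym^j\T^*$ is numerically flat, of rank $R_k=\binom{k+r-1}{r}$. Let $h_k(m)$ be the dimension of the space of sections over $U$ of its twist by $L^m$. By Lemma \ref{L:poles}, $R_k\le h_k(m)\le CR_km^n$ for $m\ge m_0$. So there is $m_1$, independent of $k$, such that $h_k(m+1)\le\frac32h_k(m)$ for some $m\in[m_0,m_1]$.

For pairs $(g_0,g)$ of such sections consider the equation
\[
g\exp^*u_0=g_0\exp^*u_1\mod (v)^k .
\]
The bundle $\exp^*L$ is filtered with graded pieces $\Sym^j\T^*\otimes L$, so this imposes at most $h_k(m+1)$ conditions. A solution is determined by $g$, and the solutions form a space of dimension at least $R_k/2$. For fixed $b$, the sections $g$ of order at least $k-b$ in $v$ form a space of dimension at most $C(R_k-R_{k-b})m_1^n$. This is less than $R_k/2$ when $k$ is large, so some solution has order $j<k-b$.

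By Lemma \ref{L:poles}, pole orders and multiplicities are bounded in terms of $m_1$. Clearing poles, we find an integer $d$ with the following property. For every $b$ there is $g_b\in R[v]$, of some order $j=j(b)$ in $v$, whose initial form has a coefficient of multiplicity at most $d$, and such that
\begin{equation}\label{E:approx}
g_bF\in R[[v]]+(v)^{j+b}R[1/h][[v]] .
\end{equation}

\emph{Step 2: an exact denominator.} We may assume that $h$ is not a unit. Write $R=R_0[[x]]$, with $R_0$ a power series ring, in very general coordinates. Then $h$ is regular in $x$, and each initial form has a coefficient which is regular in $x$ of order at most $d$. By Weierstrass division, $R[1/h]/R$ is a free $R_0$-module. The coordinates of $F,xF,\dots,x^dF$ modulo $R[[v]]$ thus form a matrix with $d+1$ columns and entries in $R_0[[v]]$.

Substitute $v=te$, with $e\in\C^r$ very general. By Weierstrass preparation, $t^{-j}g_b(te)$ is a unit times a monic polynomial of degree at most $d$ in $x$ over $R_0[[t]]$. By (\ref{E:approx}), one column is a combination of the others modulo $t^b$. So all minors of size $d+1$ vanish modulo $t^b$ after the substitution. This holds for all $b$ and for very general $e$, so the minors vanish identically. A linear relation between the columns gives a non-zero $g\in R[[v]]$ with $gF\in R[[v]]$.
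\end{proof}

\begin{cor}\label{C:gentype}
The foliation $\F$ is tangent to the fibers of every dominant rational map from $X$ to a variety $S$ of general type.
\end{cor}
\begin{proof}
Let $\sigma\in H^0(X,(\Omega^1_X)^{\otimes a})$, and let $R=\C[[x_1,\dots,x_n]]$ be the completed local ring at a closed point. Proposition \ref{P:exp} embeds $\C(X)$ in $\Frac(R[[v]])$. The valuation defined by a height one prime of $R[[v]]$ has a center on $X$, so the coefficients of $\exp^*\sigma$ in the $dx_i$ and $dv_j$ have no pole at this prime. They therefore lie in $R[[v]]$. Setting $v=0$, we see that all contractions of $\sigma$ with local sections of $\T$ are holomorphic.

We now follow Bogomolov's argument on line bundles in $\Omega^p$. Suppose that $\F$ is not tangent to the fibers. In a filtration of $\T$ with unitary flat quotients, let $\T_i$ be the first term not tangent to them. Let $p=\dim S$, and choose $m$-canonical forms $\sigma_0,\dots,\sigma_p$ on a smooth model of $S$ with the $\sigma_j/\sigma_0$ algebraically independent. On a projective manifold generically finite over $X$, they become the $m$-th powers of holomorphic $p$-forms $\omega_j=f_j\omega_0$.

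The contraction $\beta_j$ of $\omega_j$ with $\T_i$ is a non-zero $(p-1)$-form with values in the pull-back of $(\T_i/\T_{i-1})^*$. It is holomorphic, since its $m$-th tensor power is holomorphic by the first paragraph. Holomorphic forms with unitary flat coefficients are closed, so $df_j\wedge\beta_0=0$ for $j=1,\dots,p$. But a non-zero $(p-1)$-form is not divisible by $p$ independent $1$-forms.
\end{proof}

For a line bundle $L$, let $\D_U$ be the sheaf of differential operators of order at most one on $L_{|U}$ with symbol in $T\F$. It is an extension of $\T_{|U}$ by $\O_U$.

\begin{cor}\label{C:atiyah}
If $L$ is very ample, then $\D_U$ is the restriction of an extension $0\to\O_X\to\D\to\T\to0$. In particular, $\D$ is numerically flat.
\end{cor}
\begin{proof}
Take $u_0,u_1$ without common divisor, and put $Z=N+\mathrm{div}(u_1)$. At each point $y$, write $F$ in lowest terms in the factorial ring $R[[v]]$, with denominator $g=g^{(0)}+g^{(1)}+\cdots$ expanded in powers of $v$. For a prime $\mathfrak p$ of $R$, the map $R[[v]]\to\widehat{R_{\mathfrak p}}[[v]]$ is flat, so $g$ still generates the ideal of denominators of $F$ there. If $h\notin\mathfrak p$, then $F\in\widehat{R_{\mathfrak p}}[[v]]$ and hence $g^{(0)}\notin\mathfrak p$. Therefore
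\[
\theta_y=g^{(1)}/g^{(0)}\in\T^*\otimes(R[1/h]/R)
\]
is well defined. It does not change when $g$ is multiplied by a unit.

Suppose that $\mathfrak p$ has height one and lies over the generic point $z$ of a component of $Z$. The map $\widehat\O_{X,z}[[v]]\to\widehat{R_{\mathfrak p}}[[v]]$ is also flat, so $\theta_y$ and $\theta_z$ have the same polar part at $\mathfrak p$. The $\theta_z$ define a rational section $\theta$ of $\T^*(lZ)/\T^*$, for $l$ large. We have shown that it agrees with $\theta_y$ in each completed stalk, so it is regular by faithful flatness.

Over $U$ we can take $g=\exp^*u_1$, and so $\theta=d_\F u_1/u_1$ there. The coboundary of $\theta$ in $H^1(X,\T^*)$ thus restricts, up to sign, to the class of $\D_U$.
\end{proof}

\subsection{Descent to a family of abelian varieties}

\begin{prop}\label{P:descent}
In the situation (\ref{E:setting}), let $L$ be a line bundle for which $\D_U$ extends to $0\to\O_X\to\D\to\T\to0$. After a finite \'etale cover and blow-ups, there are a smooth family of abelian varieties $\A\to S$, with $\A$ and $S$ projective manifolds, and a surjective morphism $\alpha:X\to\A$ with connected fibers, such that:
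\begin{enumerate}
\item the extension is the pull-back of an extension $0\to\O_\A\to\D_\A\to\T_\A\to0$ of numerically flat bundles;
\item local sections of $\T_\A$, viewed as vector fields on $U$, project to holomorphic sections of $T_{\A/S}$;
\item local sections of $\D_\A$, viewed as operators on $L_{|U}$, are closed under brackets.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\nabla$ be the canonical connection of $\D$. After a finite \'etale cover its monodromy group is torsion free. We then use \cite[Th\'eor\`eme 4 and Section 2.2]{CCE}: the Shafarevich variety of a linear representation with torsion free image is bimeromorphic to the total space $\A$ of a smooth fibration in complex tori over a variety $S$ of general type, and the representation factors through any smooth model of it. We may take $S$ smooth and projective. A big line bundle on the Moishezon manifold $\A$ is ample on the general torus, hence on all of them, so $\A$ is projective. Blow up $X$ so that the Shafarevich map $\alpha$ is a morphism. Then $(\D,\nabla)$ comes from $\A$. Since $\alpha_*\O_X=\O_\A$, morphisms between bundles pulled back from $\A$ descend, and (1) follows.

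By Corollary \ref{C:gentype}, $d\alpha$ gives a section of $\T^*\otimes\alpha^*T_{\A/S}$ over $U$. The bundle $\Omega^1_{\A/S}$ is the pull-back of the Hodge bundle, which is nef by Griffiths' theorem. By Lemma \ref{L:poles}(1) the section is regular on $X$, and so it descends. This proves (2).

Let $\bar\delta$ denote the symbol of $\delta$. The expression $[\delta,\delta']-\nabla_{\bar\delta}\delta'+\nabla_{\bar\delta'}\delta$ is a section of $\bigwedge^2\D^*\otimes\D$ over $U$. It extends and descends for the same reasons, which gives (3).
\end{proof}

\subsection{Proof of Theorem \ref{T:reg}}
Apply Corollary \ref{C:atiyah} and Proposition \ref{P:descent} to a very ample $L$. Replacing $L$ by a power does not change $\D$, so we may assume that the sections of $L$ still embed $U$ after the cover and the blow-ups.

For $s\in H^0(X,L)$, define sections $s_k$ of $(\D^*)^{\otimes k}\otimes L$ over $U$ by
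\[
s_0=s,\qquad s_{k+1}(\delta)=(\nabla_{\bar\delta}\otimes1+1\otimes\delta)s_k .
\]
By Lemma \ref{L:poles}(2), their pole orders are bounded by an integer $c'$ independent of $k$. They thus define maps $\D_\A^{\otimes k}\to\alpha_*(L(c'N))$. The sum $\E$ of all their images is a coherent sheaf on $\A$. By the Leibniz rule it is stable under $\D_\A$.

Local sections of $\T_\A$ consequently act by regular vector fields on the projective scheme $\P(\E)$. The natural map $U\to\P(\E)$ is birational onto its image and is compatible with these vector fields. So they preserve the closure of the image, and they lift to its functorial resolution $Z$ \cite[Section 3.1]{Kol}. Let $\G$ be the foliation induced on $Z$. We have a generically bijective map from the pull-back of $\T_\A$ to $T\G$. The divisor of its determinant is numerically equivalent to $-\KG$, and $\KG$ is pseudo-effective. So this divisor is zero, and the map is an isomorphism. \qed

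\section{Structure}\label{S:structure}

\subsection{Closures of leaves}

\begin{thm}\label{T:closure}
Let $\G$ be a purely transcendental foliation with numerically flat tangent bundle on a projective klt variety $Z$, and let $V$ be the Zariski closure of a very general leaf. Then the normalization of $V$ has a finite \'etale cover which is a nilpotent model.
\end{thm}
\begin{proof}
\emph{Step 1: the abelian variety.} Let $L$ be ample on $Z$. The operators of order at most one on $L$ with symbol in $T\G$ form an extension $\D$ of $T\G$ by $\O_Z$. Apply Proposition \ref{P:descent} on a resolution $X\to Z$. Since $\pi_1(X)=\pi_1(Z)$ \cite{Tak}, the \'etale cover it requires comes from a cover of $Z$, by which we replace $Z$. We may then assume that $L$ is very ample.

The fibers of $X\to Z$ are rationally chain connected \cite{HM}, and no rational curve of $\A$ meets a very general fiber $\A_s$. So $\alpha$ descends to a morphism on a neighborhood of $V$ in $Z$, where $\D=\alpha^*\D_\A$, and it maps $V$ to such a fiber.

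The map $\T_\A\to T\A_s$ on $\A_s$ is a morphism from a numerically flat bundle to a trivial one. Its image is therefore $W\otimes\O$ for a subspace $W\subset\Lie\A_s$. Since $V$ is invariant and has a dense leaf, $A=\alpha(V)$ is a translate of the Zariski closure of $\exp W$. We regard $A$ as an abelian variety. All the leaves of $W$ in $A$ are Zariski dense. Hence a coherent sheaf on $A$ to which the vector fields in $W$ lift locally is locally free, because its Fitting ideals are invariant.

Put $\T={\T_\A}_{|A}$ and $\E=\alpha_*(L_{|V})$. The restriction of $\D_\A$ acts on $\E$, so $\E$ is a vector bundle, say of rank $e$. The variety $V$ is an invariant subvariety of $\P(\E)$.

\emph{Step 2: the principal bundle.} This step is the construction of a Picard--Vessiot torsor. Let $P_0$ be the $\mathrm{PGL}_e$-bundle of frames of $\P(\E)$. The action gives a map $\T\to\At(P_0)$ compatible with brackets. It is injective, as $\T$ acts faithfully on $V$, and its cokernel is locally free by Step 1. So it defines a regular $\mathrm{PGL}_e$-invariant foliation on $P_0$, whose leaves cover those of $W$.

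Let $P\subset P_0$ be a minimal non-empty Zariski closed invariant subset. It is smooth and irreducible, and all its leaves are dense in it. Its image in $A$ is constructible and invariant, hence equal to $A$. Each translate $Pg$ is equal to $P$ or disjoint from it. So $P\to A$ is a principal bundle under the stabilizer $H$ of $P$.

The preimage of $V$ in $P\times\P^{e-1}$ is closed and is a union of sets of the form $\text{leaf}\times\{\text{point}\}$. So it equals $P\times Z_0$ for some $Z_0$, and $V=P\times^HZ_0$. Replace $A$ by its \'etale cover $P/H^0$, replace $H$ by $H^0$, and replace $Z_0$ by the normalization of a component. This replaces $V$ by an \'etale cover of its normalization. Finally, divide $H$ and $P$ by the kernel of the action on $Z_0$. As before, $\T$ is a subbundle of $\At(P)$. Since $V$ has a dense leaf, $Z_0$ has no non-constant invariant rational function, so it has an open orbit.

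\emph{Step 3: the group.} Let $\hh=\Lie H$. The kernel of $\T\to TA$ is a subbundle of $\ad(P)$ stable under brackets with $\T$. It corresponds to an equivariant map from $P$ to a Grassmannian of $\hh$ which is constant on leaves, and hence constant. So the kernel is $P\times^H\kk$ for an ideal $\kk\subset\hh$.

A connected algebraic subgroup of $H$ whose Lie algebra lies in $\kk$ has orbits tangent to $\G$. It is trivial, because $\G$ is purely transcendental. Let $K$ be the Zariski closure of $\exp\kk$. It acts trivially on $\hh/\kk$, so the Lie algebra of the algebraic group $[H,K]$ lies in $\kk$. Hence $K$ is central, and we have the sequence (\ref{E:model}).

On $P/K$, the bundle $\T/\kk$ lifts $W$ to commuting $H/K$-invariant vector fields with Zariski dense leaves. They extend to the projective variety associated with a compactification of $H/K$ equivariant under left and right translations. There they generate a connected commutative algebraic group of automorphisms, which has an open orbit and commutes with $H/K$. A faithful transitive commutative group is its own centralizer. So $H/K$ is commutative, and $H$ is nilpotent of class at most two.
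\end{proof}

\subsection{When is a nilpotent model a group?}

\begin{lemma}\label{L:group}
Let $(Z,\G)$ be a purely transcendental nilpotent model without rational first integral. Suppose that $H$ is commutative and $W=\Lie A$, or that $\G$ has codimension one. Then $\T$ is trivial, $Z$ is an equivariant compactification of a commutative algebraic group, and $\G$ is induced by a Lie subgroup.
\end{lemma}
\begin{proof}
In the first case, $\T$ splits the Atiyah sequence modulo $\kk$, so the Atiyah class of $P$ lies in $H^1(A,\Omega^1_A)\otimes\kk$. Torsors under vector groups on $A$ are flat. So this class is, up to a constant, $\sum c_1(L_j)\otimes t_j$, where the $t_j$ form a basis of cocharacters of $H$ and the $L_j$ are line bundles. If it were non-zero, evaluation on an integral homology class would give a non-trivial cocharacter in $\kk$. This contradicts pure transcendence. Hence $\At(P)$ is trivial, and so is its degree zero subbundle $\T$.

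In the second case, $\T$ is trivial if $\kk=0$. Otherwise the central group $K=\overline{\exp\kk}$ has dimension greater than $\dim\kk$, and it acts freely on the open orbit of $Z_0$. Codimension one forces $\dim K=\dim Z_0$ and $W=\Lie A$. Then $H=K$, and we are in the first case.

Thus $\G$ is generated by the Lie algebra $H^0(A,\T)$ of global vector fields. By Chevalley's theorem its derived algebra is algebraic, hence zero by pure transcendence. The Zariski closure in $\Aut^0(Z)$ of the corresponding Lie group is commutative and has an open orbit.
\end{proof}

\subsection{Proof of Theorem \ref{T:1}}
Take $Y\times Z$ and $\G$ from Proposition \ref{P:splitklt}. If $\G$ has rank zero there is nothing more to prove. Otherwise, apply Proposition \ref{P:flat} to a log resolution of $Z$ which is an isomorphism over $Z_{\mathrm{reg}}$, with $N$ the exceptional divisor. The resulting manifold $X_1$ is a resolution of a quasi-\'etale cover $Z_1$ of $Z$. Since $\pi_1(X_1)=\pi_1(Z_1)$ \cite{Tak}, the flat bundle descends to $Z_1$. By reflexivity it is the tangent sheaf of the induced foliation. Theorem \ref{T:closure} now gives the direct assertions.

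Conversely, let $(Z,\G)$ be a nilpotent model with $\G$ not uniruled. The center of $H$ acts freely on the open orbit, so the map from the pull-back of $\T$ to $T\G$ is generically bijective. The same holds after replacing $Z_0$ by an equivariant resolution. There $\KG$ is pseudo-effective and $\det\T$ is trivial, so the map is an isomorphism. It is then an isomorphism on $Z$ too, and $\KG\sim0$. The discrepancy divisors are pseudo-effective and contracted, hence effective. \qed

\subsection{Proofs of Theorem \ref{T:2} and Corollary \ref{C:3}}
If $\F$ has numerical dimension zero, we apply Proposition \ref{P:split}, Theorem \ref{T:reg} and Theorem \ref{T:closure} in turn.

Conversely, suppose that $\F$ is not uniruled and is dominated as in the statement. Then $\G$ is not uniruled, and in both cases the foliation on $Y\times Z$ has numerically trivial canonical class. Let $f$ be a prepared model of the dominating map. By (\ref{E:ram}), the sum of $f^*\KF$ and an effective divisor is numerically equivalent to a divisor contracted in $Y\times Z$. As $\KF$ is pseudo-effective, $\nu(\KF)=0$ on the target of $f$.

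In codimension one, if $\F$ has a rational first integral, then the variety $Z$ of Proposition \ref{P:split} is a curve. Otherwise Corollary \ref{C:3} follows from Lemma \ref{L:group}. \qed

\subsection{Proof of Theorem \ref{T:4}}
Both examples are purely transcendental nilpotent models, so they have canonical singularities and trivial canonical bundle by Theorem \ref{T:1}. In both of them $W$ is a line and $\kk$ is central, so $\T$ is automatically involutive.

(1) Let $A=(\C/\Z[i])^2$. Let $L_1$ and $L_2$ be line bundles whose Chern classes $\theta_1$ and $\theta_2$ have Hermitian matrices
\[
\begin{pmatrix}1&0\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&1\\1&-1\end{pmatrix}.
\]
The vector $w=(1,\sqrt2-1)$ generates a Zariski dense subgroup of $A$, and $i_w\theta_2=\sqrt2\,i_w\theta_1$ in $H^1(A,\O_A)$. Take
\[
H=(\C^*)^2,\quad P=L_1^\times\times_AL_2^\times,\quad\kk=\C\cdot(1,\sqrt2),\quad W=\C w,\quad Z_0=\P^2 .
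\]
The contraction of the Atiyah class of $P$ with $w$ lies in $H^1(A,\O_A)\otimes\kk$. So $w$ lifts to $\At(P)/\kk$, and a lift defines $\T$. Neither $W$ nor $\kk$ is tangent to an algebraic curve, so $\G$ is purely transcendental. A rational first integral would be $H$-invariant and would then be a $W$-invariant function on $A$. So there is none.

Suppose that $\G$ is dominated as in the statement. Pure transcendence forces $Y$ to be a point, and we have $f:C\dashrightarrow Z$ with $f^*\G$ translation invariant. There is no first integral, so all leaves of $f^*\G$ are Zariski dense. In particular $C$ contains no invariant hypersurface. Locally over $A$, with fiber coordinates $x,y$ on $P$, the foliation $\G$ is annihilated by a form
\[
\sqrt2\,\frac{dx}x-\frac{dy}y+(\text{a holomorphic form on }A).
\]
Along a hypersurface of $C$ mapped to $Z\setminus P$, the pull-back of this form would have a logarithmic pole with non-zero residue, because $\sqrt2$ is irrational. The hypersurface would then be invariant. So $f$ maps $C$ to $P$ outside codimension two, and $L_1$ becomes trivial on $C$.

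On the other hand, $C\to A$ factors through a surjection $A'\to A$, where $A'$ is the abelian quotient of $C$. The kernel of $\Pic(A')\to\Pic(C)$ comes from the characters of the linear part of $C$, and lies in $\Pic^0(A')$. This contradicts the ampleness of $L_1$.

(2) Let $A$ be an elliptic curve, $M$ an ample line bundle on it, and $A^\natural$ its universal vector extension. Let $H_3$ be the Heisenberg group, whose Lie algebra has a basis $x,y,z$ with $[x,y]=z$. Let $P_3$ be the $H_3$-bundle induced from $A^\natural$ through $\exp(\C y)$, and let $t$ generate $\Lie\C^*$. Take
\[
H=\C^*\times H_3,\quad P=M^\times\times_AP_3,\quad\kk=\C(t+z),\quad W=\Lie A,\quad Z_0=\P^1\times\P^3 .
\]
The bundle $P_3$ is flat. Under the isomorphism $\ad(P)/\kk\simeq\ad(P_3)$, the Atiyah class of $P$ thus becomes a multiple of $c_1(M)\otimes z$. The subbundle of $\ad(P_3)$ spanned by $x$ and $z$ is the non-split extension of $\O_A$ by $\O_Az$. So $H^1(A,\O_Az)\to H^1(A,\ad P_3)$ is zero. Therefore $W$ lifts to $\At(P)/\kk$, and a lift defines $\T$.

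The quotient of $P$ by the center of $H$ is the commutative group $A^\natural\times\C$, and the lift induces an invariant vector field on it. Its component along $\C$ is not zero. Otherwise the lift would split modulo $\kk$ the Atiyah sequence of the reduction of $P$ to the commutative subgroup with Lie algebra $\langle t,y,z\rangle$, whereas the class $c_1(M)\otimes t$ of that sequence is non-zero modulo $\kk$. So this vector field generates a Zariski dense subgroup. Since $\exp\kk$ is dense in the center of $H$, we conclude as in (1) that $\G$ is purely transcendental and has no rational first integral.

The projection $\T\to\At(M^\times)$ is an isomorphism. Hence $T\G$ is an extension of $\O$ by $\O$ which splits on no finite cover. Suppose that an \'etale cover of $Z$ were a nilpotent model with commutative group. The fiber of a nilpotent model is rational, so its base is its Albanese variety, here an elliptic curve. The absence of first integrals then forces the new $W$ to be the whole Lie algebra. By Lemma \ref{L:group}, $T\G$ would be trivial on this cover, a contradiction. \qed

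\end{document}
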